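\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\cork}{cork}
\DeclareMathOperator{\Cliff}{Cliff}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\coker}{coker}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\newtheorem*{thmzero}{Theorem 0}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{exam}[lemm]{Example}
\newtheorem{qu}[lemm]{Question}

\title[The corank of the Wahl map]{The corank of the Wahl map of curves of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

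\begin{document}

\begin{abstract}
We determine the corank of the Wahl map of curves of genus at least $38$
and Clifford index at least $3$. It equals the largest number of
independent anticanonical sections on a K3 surface, or a ruled surface of
irregularity less than the genus, containing the curve. The only
exceptions are certain quadruple covers of elliptic curves, whose corank
is $2$. The bound $38$ is optimal. As applications we obtain sharp upper
bounds for the corank.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g$. Its \emph{Wahl
map} is
$$\Phi_C\colon \textstyle\bigwedge^2H^0(C,K_C)\longrightarrow H^0(C,3K_C),
\qquad s\wedge t\longmapsto s\,dt-t\,ds.$$
By Ciliberto--Harris--Miranda \cite{CHM}, it is surjective for a general
curve of genus $g\geq 12$. By Wahl \cite{W87} and Beauville--M\'erindol
\cite{BM}, it is not surjective when $C$ lies on a K3 surface. Wahl
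\cite{W90} proposed the problem of describing the stratification of the
moduli space of curves by the corank of $\Phi_C$. In other words, one asks
which geometric property of $C$ this number measures.

The corank has been computed for many special curves. It is $3g-2$ for
hyperelliptic curves and $g+5$ for trigonal curves (see
\cite{W90,CM,Br}). It is $10$ for smooth plane curves of large degree
\cite{W90}, and it is $h^0(S,-K_S)$ for sufficiently ample curves on a
Hirzebruch surface $S$ by Duflot--Miranda \cite{DM}. These computations
start from a surface containing $C$. In the opposite direction, the
following theorem is due to Arbarello--Bruno--Sernesi \cite{ABS} and
Ciliberto--Dedieu--Sernesi \cite{CDS}, building on Wahl \cite{W97}.

\begin{thmzero}
Assume that $g\geq 11$, $\Cliff(C)\geq 3$ and $\cork\Phi_C=r\geq 1$. Then
the canonical model of $C$ is a linear section of a normal variety of
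dimension $r+1$ which is not a cone.
\end{thmzero}

When $r=1$, this variety is a surface with canonical hyperplane sections,
and such surfaces were described by Epema \cite{Ep}. It is also shown in
\cite{CDS}, using Prokhorov's bound \cite{Pr}, that $r=1$ for hyperplane
sections of K3 surfaces when $g>37$. As far as we know, the curves with
$r\geq 2$ have not been described. Any description has to account for the
following example.

\begin{exam}\label{ex:basic}
Let $B$ be a smooth curve of genus $q$ and let $A$ be a line bundle of
degree $e\geq 3$ on $B$. Let $C$ be a smooth curve in the total space of
$A$ defined by a monic equation of degree $k\geq 2$. Then $C$ lies on
$S=\bP(\cO_B\oplus A)$, and
$$g=1+k(q-1)+\tbinom k2e,\qquad h^0(-K_S)=h^0(A-K_B)+h^0(-K_B).$$
If $g\geq 11$ and $\Cliff(C)\geq 3$, then $\cork\Phi_C\geq h^0(-K_S)$ by
Proposition \ref{prop:lower}. Thus the corank is unbounded, and irrational
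ruled surfaces contribute to it.
\end{exam}

We define
$$a(C)=\sup_S\, h^0(S,-K_S),$$
where $S$ runs over the smooth projective surfaces containing $C$ which
are either K3 surfaces, or ruled surfaces with $q(S)<g$. Our main result
answers Wahl's problem for $g\geq 38$ and $\Cliff(C)\geq 3$.

\begin{theo}\label{main}
Let $C$ be a smooth curve with $g\geq 38$ and $\Cliff(C)\geq 3$. Then
$$\cork\Phi_C=a(C),$$
except possibly when $\cork\Phi_C=2$ and $C$ is a cover of degree $4$ of
an elliptic curve.
\end{theo}

So the whole cokernel comes from a single surface. In large corank this
leads to the following statement, whose numerical form is that of Example
\ref{ex:basic}.

\begin{theo}\label{cover}
Let $C$ be a smooth curve with $g\geq 38$, $\Cliff(C)\geq 3$ and
$r=\cork\Phi_C\geq 11$. Then $C$ is a cover of degree $k\geq 2$ of a smooth
curve of genus $q$ such that
$$g\geq 1+k(q-1)+\tbinom k2\,\varepsilon(q,r),$$
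where $\varepsilon(0,r)=r-6$, $\varepsilon(1,r)=r-1$ and
$\varepsilon(q,r)=\min\{r+3q-3,\,2r+2q-4\}$ for $q\geq 2$.
\end{theo}

\begin{theo}\label{bounds}
Let $C$ be a smooth curve with $g\geq 38$ and $\Cliff(C)\geq 3$.
\begin{itemize}
\item[(1)] One has $\cork\Phi_C\leq g-11$. Equality holds if and only if
$C$ is a double cover of a non-hyperelliptic curve of genus $3$.
\item[(2)] If $C$ is not a double cover, then $\cork\Phi_C\leq (g+2)/3$.
This bound is attained whenever $g\equiv 1\pmod 3$.
\item[(3)] Assume that $C$ has no morphism of degree at least $2$ onto an
irrational curve. Then $\cork\Phi_C\leq (g+64)/10$. If moreover
$\gon(C)>2+\sqrt{8g-4}$, then $\cork\Phi_C\leq 1$.
\end{itemize}
\end{theo}

\begin{rema}
Theorem \ref{main} is false for $g=37$, and the exception in it does
occur. See Examples \ref{ex:37} and \ref{ex:ell}. For $g\geq 11$, the
condition $\Cliff(C)\geq 3$ is equivalent to $\gon(C)\geq 5$.
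\end{rema}

The paper is organized as follows. In Section 2 we recall the theory of
extensions and prove the inequality $\cork\Phi_C\geq a(C)$. In Section 3
we show that an anticanonically embedded threefold of large degree is
fibred in subvarieties of degree at most $4$. In Section 4 we apply this to
the variety of Theorem 0. Outside the exceptional case, that variety is a
scroll over a surface, and its discrepancy divisor yields the required
anticanonical sections. Section 5 contains the applications, and Section 6
the examples and some questions.

\section{Preliminaries and notation}

\subsection{Notation and conventions}
We work over $\bC$, and use \cite{KM} for the minimal model program.
\begin{itemize}
\item[$\circ$] The symbols $\sim$ and $\equiv$ stand for linear and
numerical equivalence.
\item[$\circ$] A surface is \emph{ruled} if it is birational to
$B\times\bP^1$ for a curve $B$. This includes the rational surfaces.
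\item[$\circ$] $\bP(\cE)$ parametrizes the one-dimensional quotients of
$\cE$.
\item[$\circ$] $H$ denotes the hyperplane class of a projective variety,
and also its pull-backs.
\item[$\circ$] A variety $W\subset\bP^N$ is \emph{fibred in lines} (planes,
and so on) over $T$ if there is a dominant rational map
$W\dashrightarrow T$ such that the closure of a general fibre is a line (a
plane, and so on).
\end{itemize}

\subsection{Extensions of a canonical curve}
Let $C\subset\bP^{g-1}$ be a smooth canonical curve. An \emph{extension} of
$C$ is an integral surface $\Sigma\subset\bP^g$ with
$\Sigma\cap\bP^{g-1}=C$ as schemes. It is smooth along $C$, and the
sequence
$$0\longrightarrow T_C\longrightarrow T_\Sigma|_C\longrightarrow
\cO_C(K_C)\longrightarrow 0$$
defines a class $e(\Sigma)\in H^1(C,-2K_C)=H^0(C,3K_C)^*$, up to a nonzero
scalar. Let $R(C)\subset H^1(C,-2K_C)$ be the annihilator of the image of
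$\Phi_C$. Its dimension is $\cork\Phi_C$.

We need Theorem 0 in the following precise form. For (1) see
\cite{BM,Vo}, and for (2) see \cite{W97}. Both are also in
\cite[Section 4]{CDS}. Part (3) is the existence of the universal
extension \cite[Theorem 2.1 and Section 5]{CDS}, which rests on
\cite{ABS}.

\begin{theo}\label{known}
Assume that $g\geq 11$ and $\Cliff(C)\geq 3$. Set $r=\cork\Phi_C$.
\begin{itemize}
\item[(1)] Every extension $\Sigma$ of $C$ satisfies $e(\Sigma)\in R(C)$.
\item[(2)] Two extensions whose classes agree up to a nonzero scalar differ
by a projectivity fixing $\bP^{g-1}$ pointwise. In particular,
$e(\Sigma)=0$ if and only if $\Sigma$ is a cone over $C$.
\item[(3)] If $r\geq 1$, there is a normal, arithmetically Gorenstein
variety $Y\subset\bP^{g+r-1}$ of dimension $r+1$, with $K_Y\sim-(r-1)H$ and
$Y\cap\bP^{g-1}=C$, such that every $\bP^g$ containing $\bP^{g-1}$ cuts on
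$Y$ an extension with nonzero class.
\end{itemize}
\end{theo}

\begin{lemm}\label{lines}
If an extension $\Sigma$ of a smooth canonical curve $C$ is covered by
lines, then $e(\Sigma)=0$.
\end{lemm}

\begin{proof}
Let $\Gamma$ be a smooth projective curve parametrizing a covering family
of lines. No line of $\Sigma$ lies in $\bP^{g-1}$, so intersection with
$\bP^{g-1}$ defines a morphism $h\colon\Gamma\to C$. If $h$ were constant,
$\Sigma$ would be a cone with a smooth vertex, hence a plane. So $h$ is
finite. The tangent directions of the lines split the pull-back of the
normal sequence, that is, $h^*e(\Sigma)=0$. Taking the trace gives
$e(\Sigma)=0$.
\end{proof}

\subsection{Extensions defined by anticanonical sections}
Blowing up the intersection of $C$ with an anticanonical curve is a
classical way to produce extensions (see \cite{Ep,W90,CDS,CD}). We give the
argument, since we need it on irrational ruled surfaces as well.

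\begin{prop}\label{prop:lower}
Assume that $g\geq 11$ and $\Cliff(C)\geq 3$. Let $S$ be a smooth
projective ruled surface containing $C$, with $q=q(S)<g$. Then there is an
injective linear map
$$H^0(S,-K_S)\longrightarrow R(C).$$
The image of a nonzero section is the class of an extension which is
birational to $S$, by a map restricting to the identity on $C$.
\end{prop}

\begin{proof}
Let $N=\cO_C(C)$, and let $e_S\in H^1(C,T_C\otimes N^{-1})$ be the class of
the normal sequence of $C$ in $S$. A section $\sigma$ of $-K_S$ restricts
to a homomorphism $\sigma_C\colon\cO_C(K_C)\to N$. We send $\sigma$ to
$\sigma_C\cdot e_S\in H^1(C,-2K_C)$.

Let $\sigma\neq 0$. The residues of the sections of $K_S+C$ form a subspace
of $H^0(K_C)$ of dimension at least $g-q>0$. If $\sigma_C=0$, then both
$K_S+C$ and $-K_S-C$ are effective, which gives $g=1$. So
$\sigma_C\neq 0$.

We claim that $\sigma_C(\eta)\in H^0(N)$ lifts to $H^0(S,\cO_S(C))$ for
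every $\eta\in H^0(K_C)$. If $\eta$ is the residue of $s\in H^0(K_S+C)$,
then $\sigma s$ is a lift. This proves the claim when $q=0$.

Let $q>0$ and let $f\colon S\to B$ be the ruling. By the residue theorem on
the fibres, residues have trace zero on $B$. Hence $H^0(K_C)$ is spanned by
the residues and the forms $\eta=f^*\omega|_C$ with $\omega\in H^0(K_B)$.
For such a form, $\sigma_C(\eta)$ is, up to sign, the normal component
along $C$ of the vector field $\xi$ obtained by contracting $\sigma$ with
$f^*\omega$. The field $\xi$ is tangent to the fibres of $f$, so it has a
zero. The stabilizer of a point in $\mathrm{Aut}^0(S)$ is a linear
algebraic group, and a connected linear group acts trivially on $\Pic(S)$.
Therefore the flow of $\xi$ moves $C$ inside $|C|$. Differentiating gives
the required lift.

Write the zero divisor of $\sigma_C$ as $D=\sum m_jp_j$. For each $j$, blow
up $m_j$ times in succession the point over $p_j$ on the strict transform
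of $C$. We obtain a surface $S'$ containing a curve $C'\cong C$ with normal
bundle $N(-D)\cong\cO_C(K_C)$. The class of its normal sequence is
$\sigma_C\cdot e_S$. Sections of $\cO_S(C)$ vanishing on the subscheme $D$
give sections of $\cO_{S'}(C')$. By the claim,
$H^0(\cO_{S'}(C'))\to H^0(K_C)$ is surjective.

Thus $|C'|$ defines a morphism $S'\to\bP^g$. The curve $C'$ is the
scheme-theoretic preimage of a hyperplane, and it is embedded canonically.
By Nakayama's lemma, the morphism is a closed immersion over a
neighbourhood of this hyperplane. Its image is therefore an extension
$\Sigma$ of $C$, birational to $S$, with $e(\Sigma)=\sigma_C\cdot e_S$.
This class lies in $R(C)$ by Theorem \ref{known}(1). It is nonzero by
Theorem \ref{known}(2), because a resolution of the cone over $C$ has
irregularity $g$.
\end{proof}

\begin{coro}\label{cor:lower}
Assume that $g\geq 11$ and $\Cliff(C)\geq 3$. Then $a(C)\leq\cork\Phi_C$.
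If $a(C)=\cork\Phi_C\geq 2$, then all extensions of $C$ other than cones
are birational to one ruled surface, by maps restricting to the identity
on $C$.
\end{coro}

\begin{proof}
The inequality follows from Proposition \ref{prop:lower} and, for K3
surfaces, from \cite{W87}. If $a(C)=\cork\Phi_C\geq 2$, then the map of
Proposition \ref{prop:lower} is bijective for some ruled surface $S$. Now
apply Theorem \ref{known}(2).
\end{proof}

\section{Anticanonical threefolds of large degree}

Throughout this section, $W\subset\bP^N$ is a normal Gorenstein threefold
with
$$K_W\sim -H,\qquad H^3>72.$$
Prokhorov \cite{Pr} proved that a Fano threefold with canonical Gorenstein
singularities has anticanonical degree at most $72$. So $W$ is not
canonical.

Let $\pi\colon X_0\to W$ be a relative minimal model of a resolution. Then
$X_0$ is $\bQ$-factorial and terminal, and $K_{X_0}$ is $\pi$-nef. By the
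negativity lemma,
\begin{equation}\label{eq:delta}
K_{X_0}+H\sim-\Delta_0,
\end{equation}
where $\Delta_0$ is a nonzero effective integral divisor with
$\pi(\Delta_0)\subset\Sing W$.

The next proposition belongs to adjunction theory. Its proof is the
$\#$-minimal model program of Reid and Mella \cite{Me}. The Fano threefolds
in Step 3 were classified by Campana--Flenner \cite{CF} and Sano \cite{Sa},
and Gorenstein Fano threefolds with isolated non-rational singularities
were studied by Ishii \cite{Is}. We prove directly the statement that we
need.

\begin{prop}\label{prop:fib}
Either $W$ is fibred in lines over a surface, or it is fibred over a curve
in planes, in smooth quadric surfaces, or in birational images of $\bP^2$
under base point free systems of conics.
\end{prop}

\begin{proof}
Let $X$ be a $\bQ$-factorial terminal projective threefold birational to
$W$. Let $\cH$ be the birational transform of the system of hyperplane
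sections. In this proof $H$ denotes the class of $\cH$. We call $X$
\emph{good} if the following conditions hold:
\begin{itemize}
\item[(a)] the base locus of $\cH$ is finite, and a general member
$S\in\cH$ is smooth and lies in the smooth locus of $X$;
\item[(b)] $K_X+H$ is not pseudo-effective;
\item[(c)] $H^3>72$.
\end{itemize}
By (a), $H$ is Cartier and nef. By \eqref{eq:delta}, $X_0$ is good. On a
good model there is an extremal ray $R$ with $(K_X+H)\cdot R<0$, and hence
$K_X\cdot R<0$. Let $\varphi$ be its contraction.
\medskip

{\bf Step 1.} \emph{If $\varphi$ is birational, then the result $X'$ of the
divisorial contraction or flip is good.}

Condition (b) is preserved by a $(K_X+H)$-negative step. Once (a) is known
on $X'$, condition (c) follows, since $H$ is nef on both models and its
volume does not decrease under push-forward. So it suffices to check (a).

Assume that $H\cdot R=0$. A contracted curve through a base point would lie
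in every member of $\cH$. Hence the step is an isomorphism near the base
points. Since $\cH$ descends to the target of $\varphi$, no new base point
appears. Now (a) follows from Bertini's theorem, as $\Sing X'$ is finite.

Assume that $H\cdot R>0$. A curve $\Gamma$ in a one-dimensional fibre of
$\varphi$ satisfies $K_X\cdot\Gamma\geq-1$ (see \cite{Mo}). Indeed,
$R^1\varphi_*\cO_X=R^1\varphi_*\omega_X=0$, so $\Gamma\cong\bP^1$ and
$(\omega_X\otimes\cO_\Gamma)/\text{torsion}$ has degree at least $-1$. This
degree is at most $K_X\cdot\Gamma$. Such a curve would have
$(K_X+H)\cdot\Gamma\geq 0$, so there is none. Thus $\varphi$ contracts a
divisor to a point $x$, and $x$ lies on $S'=\varphi(S)$.

Kawamata--Viehweg vanishing gives $R^1\varphi_*\cO_X(-S)=0$. Hence
$\cO_{S'}=\varphi_*\cO_S$ and $S'$ is normal. Since $-K_S$ is
$\varphi$-ample, the morphism $S\to S'$ contracts only disjoint
$(-1)$-curves. So $S'$ is smooth.

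Consider the local index one cover of the $\bQ$-Cartier divisor $S'$ at
$x$. It is \'etale away from $x$, has one point over $x$, and is terminal,
hence Cohen--Macaulay. The preimage of $S'$ is a Cartier divisor which is
smooth away from one point, so it is normal. It therefore gives a connected
\'etale cover of a punctured neighbourhood of $x$ in $S'$. This
neighbourhood is simply connected, so the index is $1$. Then $S'$ is a
smooth Cartier divisor and $X'$ is smooth at $x$. The only possible new
base point is $x$, and (a) follows.
\medskip

{\bf Step 2.} Each step above is a step of the minimal model program for
terminal threefolds. After finitely many steps we reach a good model $X$
with a Mori fibre space $X\to T$ on whose fibres $K_X+H$ is negative.

If $\dim T>0$, a general fibre $F$ is smooth, avoids the base points, and is
mapped birationally onto its image in $W$. If $\dim T=2$, then
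$0<H\cdot F<2$, so the image is a line. If $\dim T=1$, then $F$ is a del
Pezzo surface with $-K_F\equiv aH|_F$ and $a>1$. So $(F,H|_F)$ is one of
$$(\bP^2,\cO(1)),\qquad(\bP^1\times\bP^1,\cO(1,1)),\qquad(\bP^2,\cO(2)).$$
These are the cases in the statement.
\medskip

{\bf Step 3.} It remains to exclude $\dim T=0$. In this case
$-K_X\equiv(1+\lambda)H$ with $\lambda>0$, and $S$ is a del Pezzo surface.
The numbers
$$d=K_S^2=\lambda^2H^3,\qquad m=-K_S\cdot H|_S=\lambda H^3$$
are positive integers, and $H^3=m^2/d$. As $d\leq 9$ and $H^3>72$, we have
$m>d$. The normal sequence of $S$ and Noether's formula give
$c_2(X)\cdot H=12-d+m$.

Reid's formula \cite[Section 10]{Re} reads
$$24\chi(\cO_X)=-K_X\cdot c_2(X)+\sum_i\Big(r_i-\frac1{r_i}\Big),$$
where the $r_i\geq 2$ are the indices in the basket of $X$. Since
$\chi(\cO_X)=1$ and $\lambda=d/m$, we get
\begin{equation}\label{eq:basket}
\sum_i\Big(r_i-\frac1{r_i}\Big)=\frac{(m-d)(12-d-m)}{m}.
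\end{equation}
Hence $m\leq 12-d$. Together with $m^2>72d$, this forces $d=1$ and
$m\in\{9,10,11\}$.

For $m=9$ and $m=10$, the right side of \eqref{eq:basket} is $16/9$ and
$9/10$ respectively. But the left side is $0$, or $3/2$, or at least $8/3$.
For $m=11$ the basket is empty, so $K_X$ is Cartier. This contradicts
$(K_X+H)^3=-d^2/m=-1/11$.
\end{proof}

\begin{lemm}\label{base}
Assume that $W$ is fibred over a smooth curve $B$ of positive genus, either
in smooth quadric surfaces or in Veronese surfaces spanning a $\bP^5$. Then
$B$ is elliptic. In the second case, a general fibre contains a smooth
conic which lies in $\Sing W$.
\end{lemm}

\begin{proof}
Since $X_0$ has rational singularities and $g(B)>0$, the map
$X_0\dashrightarrow B$ is a morphism. A general fibre $F_0$ is smooth, and
it maps birationally onto the smooth surface $F\subset W$. Restrict
\eqref{eq:delta} to $F_0$ and push forward to $F$. We obtain an effective
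divisor $\Delta_F\in|-K_F-H|$ supported in $\Sing W$. It is a curve of type
$(1,1)$ on the quadric, or the image of a line of $\bP^2$. In both cases it
is reduced of degree $2$. This proves the last assertion.

Let $S\subset X_0$ be the preimage of a general hyperplane section. It is a
smooth surface, and $D=\Delta_0|_S$ is an effective anticanonical divisor.
Write $D=D_h+D_v$ for its horizontal and vertical parts over $B$. Since
$\Delta_F$ is reduced, so is $D_h$. Every component of $D_h$ dominates $B$,
and hence
$$2g(B)-2\leq 2p_a(D_h)-2=(K_S+D_h)\cdot D_h=-D_v\cdot D_h\leq 0.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $C$ be as in Theorem \ref{main} and set $r=\cork\Phi_C$. By Corollary
\ref{cor:lower}, we have to prove that $a(C)\geq r$ outside the exceptional
case. We may assume $r\geq 1$. Let $Y$ be the variety of Theorem
\ref{known}(3). Note that $Y$ is smooth along $C$.

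\subsection{The case $r=1$}
Let $S\to Y$ be the minimal resolution. Then $-K_S$ is effective. If
$K_S\sim 0$, then $Y$ has only rational double points, so
$q(S)=h^1(\cO_Y)=0$ and $S$ is a K3 surface. Otherwise $S$ is ruled and
$q(S)\leq g$. If $q(S)=g$, then $C$ is a section of the ruling and $Y$ is
covered by lines, which contradicts Lemma \ref{lines}. So $a(C)\geq 1$.

\subsection{General linear sections}
From now on $r\geq 2$. Consider the flags $\Lambda_1\subset\Lambda_2$ of
linear spaces of dimensions $g-1$ and $g$ such that $Y\cap\Lambda_1$ is a
smooth curve. They form an irreducible variety. For each flag,
$Y\cap\Lambda_1$ is a canonical curve of genus $g$ and $Y\cap\Lambda_2$ is
an extension of it.

The condition $\gon(Y\cap\Lambda_1)\geq 5$ is open. So is the condition
$e(Y\cap\Lambda_2)\neq 0$, because the spaces $H^1(-2K)$ have constant
dimension. Both conditions hold when $Y\cap\Lambda_1=C$. Using Lemma
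\ref{lines}, we obtain:
\begin{itemize}
\item[$(*)$] a general curve section $C'$ of $Y$ has gonality at least $5$,
and a general surface section of $Y$ is not covered by lines.
\end{itemize}

Let $W=Y\cap\bP^{g+1}$ be a general threefold section, so that $W=Y$ when
$r=2$. It is normal and Gorenstein, with $K_W\sim-H$ and $H^3=2g-2>72$.
Thus Proposition \ref{prop:fib} applies.

By $(*)$, $W$ is not fibred in planes. It is not fibred in smooth quadrics
either. Indeed, by Lemma \ref{base}, $C'$ would then be a double cover of a
curve of genus at most $1$, and so $\gon(C')\leq 4$. Two cases remain.

\subsection{The Veronese case}
Assume that $W$ is fibred over a curve $B$ in images $F$ of $\bP^2$ under
base point free systems of conics. Then $C'\to B$ has degree $4$, so
$g(B)>0$. If $F$ spanned at most a $\bP^4$, then the four points $F\cap C'$
would lie in a plane. By the geometric Riemann--Roch theorem they would
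move in a pencil, contrary to $(*)$. So $F$ is a Veronese surface in
$\bP^5$, and $B$ is elliptic by Lemma \ref{base}.

We claim that $r=2$. Suppose that $r\geq 3$. Let $\widetilde Y$ be a
resolution of $Y$. The preimage of $W$ is smooth of irregularity $1$, and
Kawamata--Viehweg vanishing gives $q(\widetilde Y)=1$. Let $G\subset Y$ be
the image of a general fibre of the Albanese map of $\widetilde Y$. By
Bertini's theorem, $G\cap\bP^{g+1}$ is an integral surface. The Albanese
map contracts the Veronese surfaces, so $G\cap\bP^{g+1}$ is one of them.
By the classification of varieties of minimal degree \cite{EH}, $G$ is a
cone over the Veronese surface:
$$G\cong\bP(1,1,1,2,\dots,2),\quad\text{with vertex }\Pi_G\cong\bP^{r-3}.$$

Since $Y$ is normal, $\dim\Sing Y\leq r-1$. By Lemma \ref{base}, for a
general $\bP^{g+1}$ the set $G\cap\Sing Y\cap\bP^{g+1}$ contains a smooth
conic. Hence $G$ contains an irreducible component $Z$ of $\Sing Y$ of
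dimension $r-1$ and degree $2$. There are only finitely many such
components, so we may take $Z$ independent of $G$.

A divisor of weighted degree $j$ on $G$ has projective degree $2j$. So $Z$
has weighted degree $1$, and it is the cone with vertex $\Pi_G$ over a
smooth conic. Thus $\Pi_G=\Sing Z$ does not depend on $G$, and $Y$ is a
cone. A point of the vertex lies outside $\bP^{g-1}$, since $Y$ is smooth
along $C$. Together with $\bP^{g-1}$ it spans a $\bP^g$ which cuts a cone
over $C$ on $Y$. This contradicts Theorem \ref{known}(3).

So $r=2$ and $Y=W$. The map to the elliptic curve $B$ is regular on the
smooth locus of $Y$, and its degree on $C$ is $H^2\cdot F=4$. This is the
exceptional case of Theorem \ref{main}.

\subsection{The scroll structure}
From now on, $W$ is fibred in lines. We shall apply the following lemma
both to $W$ and to $Y$.

\begin{lemm}\label{scroll}
Let $Z$ be $W$ or $Y$, let $n=\dim Z-1$, and let $V$ be the space of linear
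forms on $Z$. Let $S$ be a smooth projective surface and let $\cE$ be a
locally free quotient of $V\otimes\cO_S$ of rank $n$, such that
$\bP(\cE)$ maps birationally onto $Z$. Set $L=\det\cE$.
\begin{itemize}
\item[(1)] Assume that the zero scheme of $t_1,\dots,t_n\in V$ in
$\bP(\cE)$ is a smooth irreducible curve of positive genus. Then it maps
isomorphically onto the divisor $\{t_1\wedge\dots\wedge t_n=0\}\in|L|$.
\item[(2)] One has $h^0(K_S+L)\geq 2$. If $S$ is ruled, then $q(S)<g$.
\end{itemize}
\end{lemm}

\begin{proof}
(1) The zero scheme is $\bP(\coker t)$, where $t\colon\cO_S^n\to\cE$. It
contains no line, so the fibres of $\coker t$ have dimension at most $1$.
Then $\coker t$ is a line bundle on the scheme $\{\det t=0\}$, and (1)
follows.

(2) By Bertini's theorem and (1), $|L|$ contains a smooth curve $\Gamma$ of
genus $g$. Hence $h^0(K_S+L)\geq g+p_g(S)-q(S)$. This is at least $g-1$
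unless $S$ is ruled over a curve of genus $q\geq 2$. In that case, let $k$
be the degree of $\Gamma$ over the base. If $k=1$, the part of $\bP(\cE)$
over a general fibre of the ruling maps onto a linear space of dimension
$n$. A general surface section of $Z$ is then covered by lines, contrary to
$(*)$. So $k\geq 2$. The Hurwitz formula gives $g\geq 2q-1$, and therefore
$g-q\geq(g-1)/2$.
\end{proof}

\begin{lemm}\label{unique}
Exactly one line of $W$ passes through a general point of $W$.
\end{lemm}

\begin{proof}
Resolving the parameter space of the given fibration in lines, we obtain a
smooth surface $T$, a bundle $p\colon\bP(\cE)\to T$ of lines, and a
birational morphism $\bP(\cE)\to W$. Set $L=\det\cE$.

Suppose that there is another covering family of lines. Let
$\ell\subset\bP(\cE)$ be the strict transform of a general member, and set
$\gamma=p(\ell)$. Both $\ell$ and $\gamma$ are rational curves moving in
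covering families. So $K_{\bP(\cE)}\cdot\ell\leq-2$,
$K_T\cdot\gamma\leq-2$, and $\gamma$ is nef. From
$K_{\bP(\cE)}+2H\sim p^*(K_T+L)$ we get $(K_T+L)\cdot\gamma\leq 0$.

By Lemma \ref{scroll}(2), $|K_T+L|$ has a nonzero moving part $M$. It
follows that $(K_T+L)\cdot\gamma=M\cdot\gamma=0$, and the Hodge index
theorem gives $\gamma^2=0$. By adjunction, $\gamma$ is a smooth rational
curve with $K_T\cdot\gamma=-2$. Hence it is a general fibre of a ruling of
$T$, and $L\cdot\gamma=2$.

The image of $p^{-1}(\gamma)$ in $W$ is therefore a quadric surface. It is
not a cone, because it contains the image of $\ell$ in addition to the
images of the fibres of $p$. So $W$ is fibred in smooth quadrics, which we
have excluded.
\end{proof}

Let $y\in Y$ be a general point. The directions of the lines of $Y$ through
$y$ form a closed subset of the space $\bP^r$ of tangent directions at $y$.
By Lemma \ref{unique}, this subset meets a general plane in exactly one
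point. So it has dimension $r-2$, it has only one component of this
dimension, and that component is linear. Thus $y$ lies on exactly one
linear space $\bP^{r-1}\subset Y$.

These linear spaces are parametrized by a surface in the Grassmannian. Let
$S$ be the minimal resolution of its normalization, let $\cE$ be the
tautological quotient bundle of rank $r$ on $S$, and set $L=\det\cE$. We
have morphisms
$$p\colon P=\bP(\cE)\longrightarrow S,\qquad \rho\colon P\longrightarrow Y,$$
and $\rho$ is birational. The curves $E\subset S$ with $L\cdot E=0$ are the
exceptional curves of the minimal resolution. Hence they satisfy
$K_S\cdot E\geq 0$, and their intersection matrix is negative definite.

\subsection{The anticanonical sections}
Write $K_P=\rho^*K_Y-\Delta$, where $\Delta$ is a $\rho$-exceptional
integral divisor. Since $K_P\sim-rH+p^*(K_S+L)$, we have
\begin{equation}\label{eq:D}
\Delta\sim H-p^*(K_S+L).
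\end{equation}

\begin{lemm}\label{eff}
The divisor $\Delta$ is effective. The morphism $\rho$ is an isomorphism
over the smooth locus of $Y$.
\end{lemm}

\begin{proof}
By Lemma \ref{scroll}(2), there is a divisor $D\in|K_S+L|$. The divisor
$\Delta+p^*D$ is linearly equivalent to $\rho^*H$, so it is the pull-back
of its push-forward. That push-forward is effective. Hence
$\Delta+p^*D\geq 0$, and the negative part of $\Delta$ has the form $p^*G$
for an effective divisor $G$ on $S$.

Let $E$ be a component of $G$. The divisor $p^{-1}(E)$ is
$\rho$-exceptional, so $L\cdot E=H^r\cdot p^{-1}(E)=0$. If $G\neq 0$, it
follows that $(G-K_S)\cdot G<0$.

On the other hand, by \eqref{eq:D}, the positive part $\Delta+p^*G$ defines
a section of $\cE\otimes\cO_S(G-K_S-L)$ which does not vanish identically
on any component of $G$. Take its exterior product with $r-1$ general
global sections of $\cE$. As $\cE$ is globally generated, we obtain a
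section of $\cO_S(G-K_S)$ with the same property. This gives
$(G-K_S)\cdot G\geq 0$. So $G=0$.

An exceptional divisor whose centre meets the smooth locus of $Y$ has
positive discrepancy, so there is no such divisor. The second assertion
follows, since the exceptional locus of a birational morphism onto a smooth
variety has pure codimension one.
\end{proof}

Let $U$ be the $r$-dimensional space of linear forms vanishing on
$\bP^{g-1}$. By Lemma \ref{eff}, the zero scheme of $U$ in $P$ is
isomorphic to $C$. By Lemma \ref{scroll}(1), we may regard $C$ as a member
of $|L|$ on $S$, and $U\otimes\cO_S\to\cE$ is an isomorphism outside $C$.

The divisor $\Delta$ is defined by a section $\delta$ of
$\cE\otimes\cO_S(-K_S-L)$. Consider the linear map
\begin{equation}\label{eq:wedge}
\textstyle\bigwedge^{r-1}U\longrightarrow H^0(S,-K_S),\qquad
\tau\longmapsto\delta\wedge\tau.
\end{equation}
We claim that it is injective. Every nonzero $\tau$ has the form
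$t_1\wedge\dots\wedge t_{r-1}$ with $t_i\in U$. These forms cut on $Y$ an
extension $\Sigma$ of $C$, and $e(\Sigma)\neq 0$. Since $\Sigma$ meets the
smooth locus of $Y$, it has a strict transform $\Sigma'\subset P$, and
$\Sigma'\not\subset\Delta$.

For $s\in S$, the set $\rho(p^{-1}(s))\cap\Sigma$ is a linear space. If
$\Sigma'$ did not dominate $S$, then $\Sigma$ would be covered by linear
spaces of positive dimension, contrary to Lemma \ref{lines}. So for general
$s$ there is a point of $p^{-1}(s)$ at which $t_1,\dots,t_{r-1}$ vanish and
$\delta$ does not. The $t_i$ are linearly independent in the fibre of $\cE$
at $s$. Hence $\delta\wedge\tau\neq 0$, as claimed.

The injectivity of \eqref{eq:wedge} gives $h^0(-K_S)\geq r\geq 2$. So $S$
is ruled, and $q(S)<g$ by Lemma \ref{scroll}(2). Therefore $a(C)\geq r$,
and Theorem \ref{main} is proved.\qed

\section{Proof of Theorem \ref{cover} and Theorem \ref{bounds}}

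\subsection{Proof of Theorem \ref{cover}}
By Theorem \ref{main}, $C$ lies on a ruled surface $S$ with $q=q(S)<g$ and
$h^0(-K_S)=r\geq 11$. In particular $S\neq\bP^2$. Choose a ruling
$f\colon S\to B$ with fibre $F$, and set $k=C\cdot F$. Since $q<g$, we have
$k\geq 2$.
\medskip

{\bf Step 1.} Contract $S$ over $B$ onto a geometrically ruled surface
$S_1=\bP(\mathcal V)$. Then $h^0(-K_{S_1})\geq 11$. If $q=0$, this forces
$S_1=\mathbb F_j$ with $j\geq 5$. If $q\geq 1$, it forces $\mathcal V$ to be
unstable. Otherwise $\mathrm{ad}(\mathcal V)\otimes T_B$ would be
semistable of rank $3$ and non-positive degree, and would have at most $3$
sections.

In both cases $S_1$ has a negative section. Its strict transform
$\Gamma\subset S$ satisfies $-K_S\cdot\Gamma=\Gamma^2+2-2q<0$. So $\Gamma$
lies in every anticanonical divisor. Since
$(-K_S-\Gamma)|_\Gamma\sim-K_B$, we get
$$h^0(-K_S-2\Gamma)\geq r-h^0(-K_B).$$
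The sheaf $A=f_*\cO_S(-K_{S/B}-2\Gamma)$ is a line bundle, and
\begin{equation}\label{eq:A}
-K_{S/B}\sim 2\Gamma+f^*A+D
\end{equation}
for an effective vertical divisor $D$. Moreover
$h^0(A-K_B)\geq r-h^0(-K_B)$. By the theorems of Riemann--Roch and
Clifford,
$$e=\deg A\geq\varepsilon(q,r).$$

{\bf Step 2.} Let $\mu\colon S\to S_0$ be the contraction of all fibre
components disjoint from $\Gamma$. Then $S_0$ is geometrically ruled and
$\mu$ is an isomorphism near $\Gamma$. Set $n=-\Gamma^2$. On $S_0$ we have
$$-K_{S_0/B}\equiv 2\Gamma+nF,\qquad C_0=\mu(C)\equiv k\Gamma+bF,$$
and $b\geq kn$ because $C_0\cdot\Gamma\geq 0$.

Write $K_S=\mu^*K_{S_0}+\sum E_i$ and $C=\mu^*C_0-\sum m_iE_i$, where the
$E_i$ are the total transforms of the exceptional curves. Then
$0\leq m_i\leq k$. By \eqref{eq:A}, we have $\sum E_i+D\equiv(n-e)F$.
Intersecting with $C$ gives $\sum m_i\leq k(n-e)$. Therefore
\begin{align*}
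2g-2-k(2q-2)&=(K_{S_0/B}+C_0)\cdot C_0-\sum m_i(m_i-1)\\
&\geq(k-1)(2b-kn)-(k-1)k(n-e)\\
&\geq k(k-1)e.
\end{align*}
This is the required inequality.\qed

\subsection{Proof of Theorem \ref{bounds}}
Set $r=\cork\Phi_C$. For $g\geq 38$ we have
$$10<\frac{g+64}{10}<\frac{g+2}3<g-11.$$
So, in proving the three upper bounds, we may assume $r\geq 11$. Let $k$,
$q$ and $B$ be as in Theorem \ref{cover} and its proof.
\begin{itemize}
\item[$\circ$] If $q=0$, then $k\geq 5$, and so $g\geq 10(r-6)-4$.
\item[$\circ$] If $q\geq 1$ and $k\geq 3$, then $g\geq 1+3(r-1)$.
\item[$\circ$] If $k=2$, then $\gon(B)\geq 3$ and $q\geq 3$. Hence
$$g\geq\min\{r+5q-4,\ 2r+4q-5\}\geq r+11,$$
and $g=r+11$ is possible only for $q=3$.
\end{itemize}
This proves the upper bounds, and the ``only if'' part of (1).

Conversely, a double cover of a non-hyperelliptic curve of genus $3$ is as
in Example \ref{ex:basic}, with $k=2$ and $e=g-5$. There $h^0(-K_S)=g-11$.
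For (2), take in Example \ref{ex:basic} a cyclic triple cover of an
elliptic curve. Then $g=3e+1$ and $h^0(-K_S)=e+1=(g+2)/3$. By the
Castelnuovo--Severi inequality, both kinds of curves have gonality at
least $5$. So Proposition \ref{prop:lower} shows that they attain the
bounds.

It remains to prove the last assertion of (3). Suppose that $r\geq 2$.
Since $C$ covers no irrational curve, Theorem \ref{main} gives a rational
surface $S\supset C$ with $h^0(-K_S)\geq 2$. Set $d=-K_S\cdot C$. We saw in
the proof of Proposition \ref{prop:lower} that anticanonical sections
restrict injectively to $C$. Hence $\gon(C)\leq d$. In particular $d>0$,
and $C$ is nef with $C^2=2g-2+d$.

By the theorem of Miyaoka--Mori \cite[Theorem II.5.8]{Kol}, every point of
$C$ lies on a rational curve $\Gamma\subset S$ with
$C\cdot\Gamma\leq 4C^2/d$. Since $\Pic(S)$ is countable, two of these
curves are linearly equivalent and cut different divisors on $C$. Thus
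$$\gon(C)\leq\min\Big\{d,\ 4+\frac{8g-8}{d}\Big\}\leq 2+\sqrt{8g-4}.$$
This completes the proof.\qed

\section{Open problems and further discussion}

We first show that neither the genus bound nor the exception can be removed
from Theorem \ref{main}. The first example is one of the two extremal
threefolds of \cite{Pr}; see also \cite{CDS}.

\begin{exam}\label{ex:37}
Let $X=\bP(1,1,1,3)$, embedded by $\cO(6)$. A very general hyperplane
section is a K3 surface with Picard group $\mathbb Zh$, where $h^2=2$. A
general curve section $C\in|6h|$ of this surface has genus $37$, and
$\Cliff(C)=8$ by Green--Lazarsfeld \cite{GL}. In particular
$\gon(C)\geq 10$, so $C$ is not a quadruple cover of an elliptic curve.

The classes of the hyperplane sections of $X$ through $C$ depend linearly
on two parameters. If $\cork\Phi_C\leq 1$, one of these classes vanishes,
and $X$ contains a cone over $C$. The vertex of this cone has embedding
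dimension $37$, whereas $X$ has embedding dimension at most $10$
everywhere. So $\cork\Phi_C\geq 2$. Since $C$ has an extension which is a
K3 surface, Corollary \ref{cor:lower} gives $a(C)<\cork\Phi_C$.
\end{exam}

\begin{exam}\label{ex:ell}
Let $B$ be an elliptic curve, let $A$ be a line bundle of degree $m\geq 10$
on $B$, and let $b_1,b_2\in H^0(2A)$ be general. In the total space of
$A\oplus A$, consider the curve
$$C=\{y_1^2=b_1,\ y_2^2=b_2\}.$$
It has genus $4m+1$, and the three intermediate double covers of $B$ have
genera $m+1$, $m+1$ and $2m+1$. The Castelnuovo--Severi inequality gives
$\gon(C)\geq 5$. We have
$$H^0(K_C)=H^0(2A)\oplus H^0(A)y_1\oplus H^0(A)y_2\oplus\bC\,y_1y_2.$$
Together with $y_1^2$ and $y_2^2$, these sections define the embedding by
quadrics of the threefold cone over the elliptic normal curve $(B,A)$. The
curve $C$ is a linear section of this threefold.

For $\lambda\neq 0$, the equation $y_1^2-b_1=\lambda(y_2^2-b_2)$ defines an
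extension $\Sigma_\lambda$ of $C$, which is birationally a conic bundle
over $B$. The four points of $C$ over a general point of $B$ lie on each of
the conics, and their cross-ratio on the conic varies with $\lambda$. So
two general surfaces $\Sigma_\lambda$ are not birational by a map
restricting to the identity on $C$. Theorem \ref{known}(2) gives
$\cork\Phi_C\geq 2$, and Corollary \ref{cor:lower} gives
$a(C)<\cork\Phi_C$. By Theorem \ref{main}, the corank is exactly $2$.
\end{exam}

Our proof shows that every exceptional curve is a linear section of a
threefold fibred in Veronese surfaces over an elliptic curve. We have not
classified these threefolds.

\begin{qu}
Let $g\geq 38$, $\Cliff(C)\geq 3$ and $a(C)<\cork\Phi_C$. Is $C$ always cut
out by two quadrics on the threefold cone over an elliptic normal curve?
\end{qu}

In Section 4, the assumption $g\geq 38$ serves only to exclude Fano
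threefolds with canonical singularities and the threefolds in Step 3 of
Proposition \ref{prop:fib}.

\begin{qu}
Which curves with $11\leq g\leq 37$ and $\Cliff(C)\geq 3$ satisfy
$a(C)<\cork\Phi_C$?\end{qu}

\end{document}
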